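\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\disc}{\operatorname{disc}}

\title{Roth's theorem over splitting fields of power sums:\\
linear height bounds for unit equations and Thue equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
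Let $K_n$ be the splitting field of a polynomial whose coefficients are simple linear
recurrences in $n$ with real characteristic roots. We prove that Roth's theorem holds over
all the fields $K_n$ at once, with exponent $2+\varepsilon$, arbitrary moving targets, and
an error term linear in $n$ and in the heights of the targets. Consequently the solutions of
the unit equation in $K_n$ have logarithmic height $O(n)$, as Vojta's conjecture predicts.
Baker's method gives $e^{O(n)}$ in general. Every Thue equation of degree at least $3$ with
such coefficients has polynomially bounded solutions, and when the discriminant grows fast
enough relative to the right-hand side, the solutions with large $n$ lie in finitely many
power sum families. The obstacle to Roth's method over varying fields is that $m$
approximations produce exponentially many tuples of targets. We take the coefficients of
the auxiliary polynomial in a finite cover of a torus, and impose each tuple of targets on
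a single sheet of the cover.
\end{abstract}

\section{Introduction}

For a place $w$ of a number field $E$, let $|\cdot|_w$ extend the usual absolute value of
$\Q$, and put $\delta_w=[E_w:\Q_w]/[E:\Q]$. The height of $\beta\in E$ is
$h(\beta)=\sum_w\delta_w\log^+|\beta|_w$. The height of a vector, a linear form or a
polynomial is the projective height of its coefficients.

Let $k$ be a number field and $\gamma=(\gamma_1,\dots,\gamma_s)\in(k^\times)^s$. Write
$\gamma^n=(\gamma_1^n,\dots,\gamma_s^n)$ for $n\in\Z$, and
$\gamma^a=\prod_j\gamma_j^{a_j}$ for $a\in\Z^s$. Call a place $v$ of $k$
\emph{separating} if
\[
 |\gamma^a|_v\ne1\qquad\text{for all }a\in\Z^s\setminus\{0\}.
\]
For $s=1$ this just says $|\gamma|_v\neq1$. If the $\gamma_j$ are totally positive and
multiplicatively independent, all archimedean places are separating. Fix a non-empty finite
set $S$ of separating places and a non-zero
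$f\in k[T_1^{\pm1},\dots,T_s^{\pm1}][X]$. For $n\ge1$ with $f(\gamma^n,X)\neq0$, let $K_n$
be the splitting field of $f(\gamma^n,X)$ over $k$.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is a constant $C$, independent of $n$, such that
\begin{equation}\label{eq:main}
 \sum_{w\mid S}\delta_w\log^+\frac1{|\beta-\alpha_w|_w}
 \ \le\ (2+\varepsilon)\,h(\beta)+C\Bigl(n+\max_wh(\alpha_w)\Bigr)
\end{equation}
for all such $n$, all $\beta\in K_n$ and all $\alpha_w\in K_n\setminus\{\beta\}$. Here $w$
runs over the places of $K_n$ above $S$.
\end{theorem}

A \emph{power sum} is a sequence $\sum_jc_j\rho_j^n$ with algebraic coefficients $c_j$ and
non-zero algebraic \emph{roots} $\rho_j$. Let $\cE$ be the ring of integer-valued power
sums with totally real roots. It contains $2^n+3^n$, the Fibonacci numbers, and every
simple integer linear recurrence whose characteristic roots are real.

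\begin{corollary}\label{cor:main}
Let $F_n(X,Y)$ be a binary form of degree $d\geq2$ with coefficients in $\cE$, with
discriminant $D_n$ and splitting field $K_n$ over $\Q$. For $\varepsilon>0$ there is $C$
such that the following hold whenever $n\geq1$ and $D_n\ne0$.
\begin{enumerate}
\item If $y_1$, $y_2$ and $y_1+y_2$ are non-zero algebraic integers of $K_n$, then
\[
 h(y_1/y_2)\le\frac{1+\varepsilon}{[K_n:\Q]}
 \log\bigl|N_{K_n/\Q}\bigl(y_1y_2(y_1+y_2)\bigr)\bigr|+Cn .
\]
In particular $h(u)\le Cn$ if $u$ and $1-u$ are units of $K_n$.
\item If $x,y\in\Z$ and $F_n(x,y)\ne0$, then
$|F_n(x,y)|\ge e^{-Cn}\max(|x|,|y|)^{d-2-\varepsilon}$.
\item For every algebraic integer $\xi\in K_n\setminus\Q$ there is $a\in\Z$ with
$h(\xi-a)\le C(n+\log|\disc\xi|)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Treat even and odd $n$ separately, and let $\gamma$ be a basis of the group generated by
$4$ and the squares of the roots of the coefficients. Theorem~\ref{thm:main} applies with
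$S$ the set of archimedean places.

(1) We may assume $y_1\ne y_2$. Put $\beta=y_1/(y_1-y_2)$. At an archimedean place $w$ let
$M_w$ and $m_w$ be the largest and the least of $|y_1|_w,|y_2|_w,|y_1+y_2|_w$. The middle
one is at least $M_w/2$. For a suitable $\alpha_w\in\{0,1,\frac12\}$ we get
\[
 \log^+\frac1{|\beta-\alpha_w|_w}\ge\log\frac{M_w}{4m_w}
 \ge3\log M_w-\log|y_1y_2(y_1+y_2)|_w-\log16 .
\]
Integrality gives $\sum_{w\mid\infty}\delta_w\log M_w\ge h(y_1/y_2)\geq h(\beta)-\log2$.
Now use \eqref{eq:main} with a smaller $\varepsilon$.

(2) We may assume $\gcd(x,y)=1$ and, by symmetry, $|x|\le|y|$. The roots $\theta$ of
$F_n(X,1)$ have height $O(n)$ and mutual distances at least $e^{-O(n)}$. Hence
$|F_n(x,y)|\ge e^{-O(n)}|y|^d\min_\theta|x/y-\theta|$. Use \eqref{eq:main} with
$\beta=x/y$ and with $\alpha_w$ the root nearest to $\beta$ at $w$.

(3) The differences of distinct conjugates of $\xi$ divide $\disc\xi$. By (1) their ratios
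have height $O(n+\log|\disc\xi|)$. Their product is $\pm\disc\xi$, so each difference
obeys the same bound. Take for $a$ the integer part of the mean of the conjugates.
\end{proof}

Once the solutions of a Thue equation have height $O(n)$, the Subspace Theorem describes
them.

\begin{theorem}\label{thm:thue}
Let $F_n$ be as above with $d\ge3$. Let $b_n\in\cE$ be non-zero for large $n$, and suppose
that $|D_n|/|b_n|^{2d-2}\to\infty$. There are an integer $e\ge1$ and finitely many triples
$(r,A,B)$, with $r\in\Z$ and $A,B$ power sums satisfying
$F_{et+r}(A(t),B(t))=b_{et+r}$ identically in $t$, such that every integer solution of
\[
 F_n(x,y)=b_n
\]
with $n$ large is of the form $(n,x,y)=(et+r,A(t),B(t))$. If the coefficients of $F_n$ and
$b_n$ have rational roots, then $A$ and $B$ have positive rational roots.
\end{theorem}

\begin{corollary}\label{cor:pencil}
Let $F,F'\in\Z[X,Y]$ be forms of degree $d\ge3$, where $F$ has non-zero discriminant and no
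zero in $\mathbb P^1(\Q)$. Let $p>q\ge1$ and $b\ne0$ be integers. Then
$p^nF(x,y)+q^nF'(x,y)=b$ has no integer solution when $n$ is large.
\end{corollary}

\begin{proof}
Here $D_n\sim p^{(2d-2)n}\disc F$. Suppose that a pair $(A,B)$ of Theorem~\ref{thm:thue}
takes integer values infinitely often. It then agrees infinitely often with its Galois
conjugates, so its coefficients are rational. Thus $(A(t):B(t))$ tends to a point of
$\mathbb P^1(\Q)$. Dividing the equation by $p^n\max(|x|,|y|)^d$ shows that this point is a
zero of $F$.
\end{proof}

\paragraph{Relation to earlier work.}
Over a fixed field, \eqref{eq:main} is Vojta's theorem on moving targets \cite{V96}. For
approximations of degree $d$ from varying fields, Roth's method gives Wirsing's exponent
$2d$ \cite{Wi}. This is too large for the unit equation, which needs an exponent below $3$.
Vojta's conjecture for algebraic points \cite{V87} predicts that the exponent $2$ survives
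at the price of the logarithmic discriminant, which for $K_n$ is $O(n)$.

The unconditional bounds for unit, Thue and discriminant equations come from linear forms in
logarithms; see \cite{EG}. They involve the regulator, and for $K_n$ they give heights
$e^{O(n)}$ in general. Much better bounds were known in two situations. In the first, a
system of small units is available, as in the split families of Thomas \cite{Th} and their
analogues with recurrence coefficients \cite{HVZ}. In the second, the roots have good
rational Pad\'e approximations, as in \cite{Ch}. Corollary~\ref{cor:main} needs neither. To
our knowledge it was open for general families of this kind, already for cubic forms.

Corvaja and Zannier \cite{CZ98,CZ02} treat algebraic functions of power sums by applying
the Subspace Theorem to truncated Puiseux series. Their method reaches solutions of height
$O(n)$, and we use it in Section~\ref{sec:small}. Theorem~\ref{thm:main} concerns the
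complementary range $h(\beta)/n\to\infty$, where the truncations have unbounded length. In
its proof, the sorting of places by branches of an algebraic function goes back to
Sprind\v zuk and Bombieri \cite{Bo}. The use of filtrations and of the law of large numbers
follows Faltings and W\"ustholz \cite{FW}, and the treatment of $S$-units is that of Ridout
\cite{Ri}. Like Roth's theorem, our results are ineffective. We do not prove the
corresponding statements for arbitrary number fields of bounded degree.

\paragraph{The idea.}
Take counterexamples $\beta_i\in K_{n_i}$, $1\le i\le m$. A place of the compositum can
restrict to any $m$-tuple of places of the $K_{n_i}$. Roth's polynomial would therefore have
to vanish to high order at up to $|G|^m$ points for each $v\in S$, where $G$ is the Galois
group of $f$. There are not enough coefficients for this.

We let the coefficients be functions on the $m$-th power of the Galois cover of the torus
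defined by $f$. At a separating place, $\gamma^n$ is so far out in the torus that the cover
splits into $|G|$ convergent sheets, and each place of $K_n$ selects one of them. On each
tuple of sheets we require vanishing at the matching tuple of targets only. Conditions and
unknowns are then both multiplied by $|G|^m$. Telling the sheets apart requires a very large
degree in $T$. But $\gamma^n$ is a unit outside a fixed finite set of places, and at each of
these most monomials are of moderate size. So the large degree costs almost nothing in the
product formula.

\section{Labels}\label{sec:labels}

For a place $v$ of $k$ put $\ell_v(a)=-\log|\gamma^a|_v$, and write $|a|=\sum_j|a_j|$. For
$v\in S$ the homomorphism $\ell_v:\Z^s\to\mathbb R$ is injective.

\begin{lemma}\label{lem:dominant}
For every $\rho\geq1$ there is $c_0>0$ with the following property. If $Q\in\Qb[T]$ is
non-zero of degree at most $\rho$ and $Q(\gamma^n)=0$, then $h(Q)\ge c_0n-1/c_0$.
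\end{lemma}

\begin{proof}
Fix $v\in S$. Scale $Q$ so that its monomial with the least $\ell_v$ has coefficient $1$.
At each place above $v$ this term must be cancelled. So some other coefficient has absolute
value at least $e^{\lambda n}(\rho+1)^{-s}$ there, where
$\lambda=\min_{0<|a|\le2\rho}|\ell_v(a)|>0$. The other places contribute non-negatively to
the height.
\end{proof}

In particular, a fixed non-zero Laurent polynomial does not vanish at $\gamma^n$ for large
$n$.

Let $v\in S$. Call a basis $a_1,\dots,a_s$ of $\Z^s$ \emph{positive} if all
$\ell_v(a_j)>0$. By Perron's algorithm \cite{Za}, any finite set of vectors with
$\ell_v>0$ lies in the monoid generated by some positive basis. The rings
$k[[z_1,\dots,z_s]][T^{\pm1}]$, with $z_j=T^{a_j}$, therefore form a directed system. Let
$\cA_v$ be their union. It is a domain in which every non-zero Laurent polynomial is a unit.
Each of its elements is a series $\sum_a\varphi_aT^a$ for which there is $c$ with
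\begin{equation}\label{eq:support}
 \varphi_a\ne0\ \Longrightarrow\ |a|\le c\,(\ell_v(a)+c).
\end{equation}

\begin{lemma}\label{lem:split}
After a finite extension of $k$, with $S$ replaced by the places above it, there is $e\ge1$
such that $f(\gamma^rT^e,X)$ splits into linear factors over $\cA_v$ for all $v\in S$ and
all $-e<r\le0$.
\end{lemma}

\begin{proof}
We may suppose that $f$ is squarefree. Multiplying its roots by its leading coefficient and
by a monomial, we make $f$ monic, with $\ell_v>0$ on all exponents of the other
coefficients. For a suitable positive basis these coefficients lie in $k[z]$, and the
discriminant is a monomial times a unit of $k[[z]]$. By the Abhyankar--Jung theorem
\cite{Ab}, such a polynomial splits over $\Qb[[z_1^{1/e},\dots,z_s^{1/e}]]$ for some $e$.
Each root has finitely many Galois conjugates, so its coefficients lie in a number field.
Take $e$ common to all $v\in S$, and adjoin these coefficients and $e$-th roots of the
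$\gamma_j$.
\end{proof}

It suffices to prove Theorem~\ref{thm:main} after extending $k$, and in each residue class
of $n$ modulo $e$. \emph{From now on $f$ splits over every $\cA_v$, $v\in S$.}

Let $L$ be the splitting field of $f$ over $k(T)$, with Galois group $G$. Fix embeddings
$\iota_v:L\to\cA_v$ over $k(T)$. They commute with the partial derivatives. Since
$\cA_v\otimes_k\Qb$ is a domain, so is $L\otimes_k\Qb$. Choose a normal basis
$(g\omega)_{g\in G}$ of $L/k(T)$ with $\omega$ integral over $k[T^{\pm1}]$. For a suitable
non-zero $\Delta\in k[T]$,
\[
 \cB=\bigoplus_{g\in G}k[T^{\pm1},\Delta^{-1}]\,g\omega
\]
is the integral closure of $k[T^{\pm1},\Delta^{-1}]$ in $L$ and is \'etale over it. We also
arrange that $\cB$ contains the roots of $f$, and that the leading coefficient of $f$ and
the $g\omega-\omega$, $g\neq1$, are units of $\cB$.

Let $n$ be large, so that $\Delta(\gamma^n)\ne0$. The $k$-homomorphisms $x:\cB\to\Qb$ with
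$x(T)=\gamma^n$ are permuted simply transitively by $G$. Fix one, and enlarge $K_n$ to
$x(\cB)$. Then $[K_n:k]\le|G|$, and $h(x(b))=O(n)$ for each fixed $b\in\cB$. For a
multi-index $\mu$ put $\partial^\mu=T^\mu(\partial/\partial T)^\mu/\mu!$. These operators
preserve $\cB$.

\begin{lemma}[Eisenstein bounds]\label{lem:eis}\leavevmode
\begin{enumerate}
\item Let $b\in\cB$ and $\iota_v(b)=\sum\varphi_aT^a$. There are numbers $A_u\ge1$, indexed
by the places of $k$ and almost all equal to $1$, with $|\varphi_a|_u\le A_u^{|a|+1}$.
\item There are numbers $A_w\ge1$, indexed by the places of $K_n$, with
\[
 |x(\partial^\mu g\omega)|_w\le A_w^{|\mu|+1}\quad\text{for all }g,\mu,\qquad
 \sum_w\delta_w\log A_w\le cn ,
\]
where $c$ does not depend on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a power series $Y(t)$ with $Y(0)=0$ solves $Y=\Psi(t,Y)$, where $\Psi$ is a
polynomial with $\Psi(0,0)=\Psi_Y(0,0)=0$. By the method of majorants, the coefficient of
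$t^\mu$ has absolute value at most $(c_w\max(1,|\Psi|_w))^{2|\mu|}$. Here $c_w=1$ at finite
places, and otherwise $c_w$ depends only on $s$ and $\deg\Psi$.

The algebraic power series form the henselization of $k[z]_{(z)}$. So each of them is a
rational function, regular at the origin, of $z$ and one such $Y(z)$. This gives (1).

For (2), substitute $T_j=\gamma_j^n(1+t_j)$ and $g\omega=x(g\omega)+Y$ in the minimal
equation of $\omega$. Its $Y$-derivative at the origin is non-zero. Dividing by it gives an
equation of the above shape, of bounded degree, with coefficients of height $O(n)$.
\end{proof}

By Lemma~\ref{lem:eis}(1) and \eqref{eq:support}, and because $\cB$ is finitely generated,
all the series $\iota_v(b)$ converge absolutely in $k_v$ at $T=\gamma^n$ once $n$ is large.
Their sums define a homomorphism $x_v:\cB\to k_v$ with $x_v(T)=\gamma^n$.

\begin{lemma}\label{lem:label}
Let $n$ be large and $v\in S$. Every place $w\mid v$ of $K_n$ comes from a unique
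$k$-embedding $\sigma_w:K_n\to k_v$, and $\sigma_w\circ x=x_v\circ g_w$ for a unique
$g_w\in G$. Different places above $v$ have different \emph{labels} $g_w$.
\end{lemma}

\begin{proof}
If $\sigma:K_n\to\overline{k_v}$ is a $k$-embedding, then $\sigma\circ x=x_v\circ g$ for a
unique $g$, by simple transitivity. Since $K_n=x(\cB)$, the image of $\sigma$ lies in $k_v$,
and $g$ determines $\sigma$.
\end{proof}

\section{Inputs}\label{sec:inputs}

\begin{lemma}[{Siegel's lemma, \cite[Section~2.9]{BG}}]\label{lem:siegel}
Consider a homogeneous linear system over a number field $E$ in $M$ unknowns, of rank at
most $M/2$, whose equations have height at most $A$. It has a non-zero solution in $E^M$ of
height at most $A+\log M+\log|\disc E|$.
\end{lemma}

\begin{theorem}[{Product theorem, \cite{Fa,Ev}}]\label{thm:product}
Given $p\ge2$, positive integers $s_1,\dots,s_p$ and $\sigma>0$, there is $c_1$ with the
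following property. Let $R_1,\dots,R_p$ be positive integers with $R_i/R_{i+1}\ge c_1$. Let
$Q\ne0$ be a polynomial over $\Qb$ in $p$ blocks of $s_1,\dots,s_p$ variables, of degree at
most $R_i$ in the $i$-th block. Suppose that all derivatives of $Q$ of multi-order
$(\mu_i)$ with $\sum_i|\mu_i|/R_i\le\sigma$ vanish at an algebraic point
$(y_1,\dots,y_p)$. Then for some $i$ there is a non-zero polynomial $Q'$ over $\Qb$ with
\[
 Q'(y_i)=0,\qquad\deg Q'\le c_1,\qquad R_i\,h(Q')\le c_1\bigl(R_1+h(Q)\bigr).
\]
\end{theorem}

In \cite{Ev} the conclusion is that the point lies on a proper product subvariety whose
degrees and heights obey such bounds. One obtains $Q'$ by specializing the Chow form of a
proper factor.

\begin{theorem}[{Moving targets, \cite{V96}, \cite[Section~6.5]{BG}}]\label{thm:moving}
Fix a number field $E$, a finite set $\Sigma$ of its places and $\varepsilon>0$. There is no
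infinite sequence of tuples $(\beta,(\alpha_w)_{w\in\Sigma})$ in $E$ with
$1+\max_wh(\alpha_w)=o(h(\beta))$ and
$\sum_{w\in\Sigma}\delta_w\log^+|\beta-\alpha_w|_w^{-1}\ge(2+\varepsilon)h(\beta)$.
\end{theorem}

\begin{theorem}[{Subspace Theorem, \cite[Chapter~7]{BG}}]\label{thm:subspace}
Let $\Sigma$ be a finite set of places of $k$ and let $\varepsilon>0$. For $v\in\Sigma$ let
$L_{v,1},\dots,L_{v,M}$ be independent linear forms on $k^M$. The non-zero $y\in k^M$ with
\[
 \sum_{v\in\Sigma}\delta_v\sum_{i=1}^M\log\frac{|y|_v}{|L_{v,i}(y)|_v}\ge(M+\varepsilon)h(y)
\]
lie in finitely many hyperplanes.
\end{theorem}

\section{The filtration}\label{sec:filtration}

Put $\nu_*=(2+\varepsilon)[k:\Q]\,|G|$. Until the end of Section~\ref{sec:end}, the letter
$c$ denotes constants that depend only on $\varepsilon$ and on the fixed data of
Section~\ref{sec:labels}.

Let $1\leq n\le H\le N$, and let $\kappa$ be larger than a suitable such constant. Put
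\[
 I=\lfloor\kappa N/n\rfloor,\qquad J=\lfloor N/H\rfloor .
\]
Let $V\subset(\cB\otimes_k\Qb)[X]$ be the $\Qb$-space with \emph{standard basis}
\[
 T^a\,(g\omega)\,X^j,\qquad|a|\le I,\quad g\in G,\quad0\le j\le J .
\]
Fix $v\in S$ and, for each $g\in G$, numbers $\alpha_g\in\Qb$ and $\nu_g\in[0,\nu_*]$. The
\emph{expansion of $P\in V$ on the sheet $g$} is obtained by applying $\iota_v\circ g$ to
the factor $\cB$ and putting $X=\alpha_g+Y$. Write it as $\sum_{a,j}p_{g,a,j}T^aY^j$. The
\emph{weight} of $(g,a,j)$ is
\begin{equation}\label{eq:weight}
 n\,\ell_v(a)+\nu_g\,(Hj-N/2).
\end{equation}
Let $\ord P$ be the least weight of a triple with $p_{g,a,j}\ne0$.

\begin{proposition}\label{prop:basis}
There are a basis $(\Phi)$ of $V$ and real numbers $o(\Phi)\le\ord\Phi$ such that
\[
 |o(\Phi)|\le c\kappa N,\qquad
 \frac1{\dim V}\sum_\Phi o(\Phi)\ge-c\Bigl(\frac N\kappa+H\Bigr).
\]
\end{proposition}

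\begin{proof}
\emph{A coarser order.} Let $\ord^0P$ be the least value of $n\ell_v(a)$ with
$p_{g,a,j}\ne0$. It does not depend on the $\alpha_g$. The matrix
$\Omega=(\iota_v(gg'\omega))_{g,g'}$ is a fixed invertible matrix over $\cA_v$. Hence
$\ord^0P$ differs by at most $cn$ from the least $n\ell_v(a)$ among the standard basis
elements occurring in $P$. It follows that $|\ord^0P|\le c\kappa N$ for $P\ne0$. Also, as
the range of $a$ is symmetric, the mean of $\ord^0$ over the standard basis is at least
$-cn$.

\emph{Approximate idempotents.} Put $e_g=\sum_{g'}\Omega^*_{g',g}\,g'\omega$, where
$\Omega^*$ is obtained from $\Omega^{-1}$ by keeping only the terms with
$\ell_v(a)\le\nu_*N/n+c$. By \eqref{eq:support} these terms have $|a|\le cN/n$. For a
suitable $c$, the expansion of $e_g$ is $1$ on the sheet $g$ and $0$ on the other sheets, up
to terms with $n\ell_v(a)>\nu_*N$. Consider the elements of $V$
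\begin{equation}\label{eq:special}
 \Phi=T^a\,e_g\,(X-\alpha_g)^j,\qquad|a|\le I-cN/n,\quad g\in G,\quad0\le j\le J .
\end{equation}
There are at least $(1-c/\kappa)\dim V$ of them. The second term of \eqref{eq:weight} always
lies in $[-\nu_*N/2,\nu_*N/2]$, so
\[
 \ord^0\Phi=n\ell_v(a),\qquad\ord\Phi\ge o(\Phi):=\ord^0\Phi+\nu_g(Hj-N/2).
\]

\emph{Completion to a basis.} The initial part of \eqref{eq:special} for $\ord^0$ is the
single monomial $T^aY^j$ on the sheet $g$. These initial parts are linearly independent. So
the elements \eqref{eq:special} extend to a basis of $V$ which contains a basis of every
subspace $\{\ord^0\ge t\}$. Such a basis maximizes the sum of $\ord^0$ among all bases, and
therefore its mean $\ord^0$ is at least $-cn$. For the added elements put
$o(\Phi)=\ord^0\Phi-\nu_*N/2$. The mean of $Hj-N/2$ over $0\le j\le J$ is at least $-H/2$.
Hence the mean of $o$ is at least $-cn-\nu_*H/2-c\nu_*N/\kappa$.
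\end{proof}

\section{The construction}\label{sec:construction}

Suppose that Theorem~\ref{thm:main} is false. Then there is a sequence of tuples
$(n,\beta,(\alpha_w))$ violating \eqref{eq:main} with $C\to\infty$. Put
\[
 H=h(\beta),\qquad t=n+\max_wh(\alpha_w).
\]
By Liouville's inequality the left side of \eqref{eq:main} is at most $c(H+t)$, so
$H/t\to\infty$. By Theorem~\ref{thm:moving} no value of $n$ occurs infinitely often, so
$n\to\infty$.

\paragraph{Targets and exponents.}
For a member of the sequence and $w\mid S$ put
\[
 \nu_w=\min\Bigl(\nu_*,\ \frac1H\log^+\frac1{|\beta-\alpha_w|_w}\Bigr).
\]
If $\nu_w=0$, replace $\alpha_w$ by $0$. Since $\delta_w\nu_*\ge2+\varepsilon$, we have
\begin{equation}\label{eq:approx}
 \sum_{w\mid S}\delta_w\nu_w\ge2+\varepsilon,\qquad
 |\beta-\alpha_w|_w\le e^{-\nu_wH}\max(1,|\beta|_w).
\end{equation}
For each $v\in S$, give the sheet $g_w$ the data $(\alpha_w,\nu_w)$, for $w\mid v$. Give the
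remaining sheets the data $(0,0)$. This is unambiguous by Lemma~\ref{lem:label}.

\paragraph{Fixed parameters.}
Let $S_0$ be the finite set of places of $k$ outside $S$ with $\ell_v\ne0$. Put
$q=|S|+|S_0|$ and $\eta=\varepsilon/(8q)$. Choose $\kappa$ large, and then an integer $m$
large in terms of $\kappa$. Finally let $\Lambda$ be large in terms of $\kappa$ and $m$.
From now on, constants implied by $O(\cdot)$ may depend on $\kappa$ and $m$ as well as on
the fixed data. They do not depend on $\Lambda$ or on the choices that follow.

\paragraph{Approximations.}
Choose $m$ members of the sequence, marked by an index $i$, and then a number $N$. We
require that $H_i\ge\Lambda t_i$, and that each term of
\[
 1,\ n_1,\ H_1,\ n_2,\ H_2,\ \dots,\ n_m,\ H_m,\ N
\]
after the first is at least $\Lambda$ times the preceding one. Let $x_i:\cB\to K_{n_i}$ be
the chosen homomorphisms, and let $I_i,J_i,V_i$ be as in Section~\ref{sec:filtration}. The
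compositum $E$ of the $K_{n_i}$ is generated by $O(1)$ numbers of bounded degree and of
height $O(n_m)$. Thus
\begin{equation}\label{eq:small}
 I_i,\quad J_it_i,\quad H_i,\quad\log N,\quad\log|\disc E|\qquad\text{are all }O(N/\Lambda).
\end{equation}

\paragraph{The auxiliary function.}
Put $\mathcal V=V_1\otimes\dots\otimes V_m$. The coordinates, the norms $|P|_w$ and the
height of $P\in\mathcal V$ refer to the product of the standard bases. For $v\in S$, $P$ has
an expansion on each tuple of sheets $g=(g_i)\in G^m$. Its coefficients $p_{g,a,j}$ are
indexed by tuples $a=(a_i)$ and $j=(j_i)$. The weight of $(g,a,j)$ is the sum of the $m$
weights \eqref{eq:weight}. By \eqref{eq:support}, only exponents with
\begin{equation}\label{eq:support2}
 |a_i|\le c\,\bigl(\ell_v(a_i)+cI_i\bigr)
\end{equation}
can occur.

\begin{lemma}\label{lem:aux}
There is a non-zero $P\in\mathcal V$ with coordinates in $E$ and $h(P)=O(N/\Lambda)$ such
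that
\begin{enumerate}
\item for $v\in S$, we have $p_{g,a,j}=0$ whenever $(g,a,j)$ has weight less than
$-\eta mN$;
\item for $v\in S_0$, no standard basis element with $\sum_in_i\ell_v(a_i)<-\eta mN$ occurs
in $P$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Rank.} Fix $v\in S$, and take in each $V_i$ the basis of
Proposition~\ref{prop:basis}. A product $\Phi_1\otimes\dots\otimes\Phi_m$ satisfies (1) at
$v$ if $\sum_io(\Phi_i)\ge-\eta mN$. Choose the $\Phi_i$ uniformly and independently. For
large $\kappa$ and $\Lambda$ the sum has mean at least $-\eta mN/2$, and its variance is at
most $cm\kappa^2N^2$. By Chebyshev's inequality, the equations (1) at $v$ have rank at most
\[
 \frac{c\kappa^2}{\eta^2m}\dim\mathcal V\le\frac{\dim\mathcal V}{2q}.
\]
The same bound holds for (2) at each $v\in S_0$, because $n_i\ell_v(a_i)$ has mean zero on
the standard basis and is at most $c\kappa N$ in absolute value. The total rank is thus at
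most $\frac12\dim\mathcal V$.

\emph{Height.} Consider a non-trivial equation $p_{g,a,j}=0$ from (1). By
\eqref{eq:support2}, $n_i\ell_v(a_i)\ge-c\kappa N$ for all $i$. As the weight is negative,
$n_i\ell_v(a_i)=O(N)$, and so $|a_i|=O(N/\Lambda)$. The coefficients of the equation are
products over $i$ of numbers
\begin{equation}\label{eq:entry}
 \varphi_{a_i-a'}\binom{j'}{j_i}\alpha^{\,j'-j_i},\qquad|a'|\le I_i,\quad j_i\le j'\le J_i .
\end{equation}
Here $\varphi$ is one of the series $\iota_v(g'\omega)$, and $\alpha$ is the target of the
$i$-th member on the sheet $g_i$, so that $h(\alpha)\le t_i$. By Lemma~\ref{lem:eis}(1) and
\eqref{eq:small}, the equation has height $O(N/\Lambda)$. Since
$\log\dim\mathcal V=O(\log N)$, Lemma~\ref{lem:siegel} gives $P$.
\end{proof}

\section{Non-vanishing}\label{sec:nonzero}

For tuples $\mu=(\mu_i)$ and $j=(j_i)$, apply $\partial^{\mu_i}$ and
$(\partial/\partial X_i)^{j_i}/j_i!$ in the $i$-th factor of $P$. Then specialize $\cB$ by
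$x_i$ and $X_i$ to $\beta_i$. Call the result $\xi_{\mu,j}\in E$. Up to non-zero factors,
these are the Taylor coefficients of $P$ in the \'etale coordinates $(T,X)$ at the point
$(x_i,\beta_i)_i$.

\begin{lemma}\label{lem:nonzero}
If $\Lambda$ is large, then $\xi_{\mu,j}\ne0$ for some $(\mu,j)$ with
\begin{equation}\label{eq:index}
 \sum_{i=1}^m\bigl(n_i|\mu_i|+H_ij_i\bigr)\le N .
\end{equation}
\end{lemma}

\begin{proof}
Since $\cB\otimes_k\Qb$ is a domain, so is its $m$-th tensor power over $\Qb$. Hence the norm
\[
 Q=\prod_{g\in G^m}gP
\]
is non-zero. Write $P=\sum_gP_g\cdot(g_1\omega\otimes\dots\otimes g_m\omega)$, where the
$P_g$ are Laurent polynomials. Because $\omega$ is integral over $k[T^{\pm1}]$, $Q$ is a form
of degree $|G|^m$ in the $P_g$ whose coefficients are fixed Laurent polynomials. So
$h(Q)=O(N/\Lambda)$. After multiplication by a monomial, $Q$ is a polynomial of degree at
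most $\lceil\rho N/n_i\rceil$ in the $i$-th block of variables $T$, and at most
$\lceil\rho N/H_i\rceil$ in $X_i$. Here $1\le\rho=O(1)$.

Suppose the lemma is false. Every factor $gP$ is regular at the point $(x_i,\beta_i)_i$. So
all derivatives of $Q$ of orders satisfying \eqref{eq:index} vanish at
$(\gamma^{n_1},\beta_1,\dots,\gamma^{n_m},\beta_m)$. Consecutive degree bounds have ratio at
least $\Lambda/2$, and the first is $O(N/\Lambda)$. Apply Theorem~\ref{thm:product} with
$p=2m$ and $\sigma=1/(2\rho)$. It gives $i$ and a non-zero $Q'$ of degree $O(1)$ with
\[
 Q'(\gamma^{n_i})=0,\quad h(Q')=O(n_i/\Lambda),\qquad\text{or}\qquad
 Q'(\beta_i)=0,\quad h(Q')=O(H_i/\Lambda).
\]
For large $\Lambda$ the first alternative contradicts Lemma~\ref{lem:dominant}. The second
contradicts $H_i=h(\beta_i)\le h(Q')+\log2$.
\end{proof}

Fix such a pair $(\mu,j)$, and put $\xi=\xi_{\mu,j}$.

\section{Upper bound at every place}\label{sec:upper}

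For a place $w$ of $E$ put
\[
 B_w=\log|P|_w+\sum_{i=1}^mJ_i\log^+|\beta_i|_w .
\]
Let $A_{i,w}$ be the number that Lemma~\ref{lem:eis}(2) attaches to the restriction of $w$
to $K_{n_i}$. If $w\mid S$, let $\alpha_{i,w}$ and $\nu_{i,w}$ be the target and the
exponent attached to that restriction.

\begin{proposition}\label{prop:upper}
If $w$ does not lie above $S$, then
\begin{equation}\label{eq:away}
 \log|\xi|_w\le B_w+\sum_i(|\mu_i|+1)\log A_{i,w}
 +\mathbf 1_{w\mid S_0}\,\eta mN+\mathbf 1_{w\mid\infty}\,O(N/\Lambda).
\end{equation}
If $w$ lies above $S$ and $\Lambda$ is large, then
\begin{equation}\label{eq:at}
 \log|\xi|_w\le B_w-\frac N2\sum_i\nu_{i,w}+\eta mN+\nu_*N+O(N/\Lambda).
\end{equation}
\end{proposition}

\begin{proof}
For \eqref{eq:away}, write $P$ in the standard basis and use the Leibniz rule, together with
$\partial^\mu T^a=\binom a\mu T^a$. The monomials $\prod_i\gamma^{n_ia_i}$ have absolute
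value $1$ unless $w\mid S_0$. In that case those that occur are at most $e^{\eta mN}$, by
Lemma~\ref{lem:aux}(2). The derivatives of the $g\omega$ are bounded by
Lemma~\ref{lem:eis}(2). The binomial coefficients are integers. Their sizes and the number
of terms are at most $e^{O(N/\Lambda)}$.

Now let $w\mid v\in S$. Let $g_i$ be the label of the restriction of $w$ to $K_{n_i}$. By
Lemma~\ref{lem:label}, $w$ embeds $E$ in $k_v$. Under this embedding, $x_i$ becomes
summation of the expansion on the sheet $g_i$ at $T=\gamma^{n_i}$. This sheet carries the
data $(\alpha_{i,w},\nu_{i,w})$. Hence, in $k_v$,
\begin{equation}\label{eq:series}
 \xi=\sum_{a,l}p_{g,a,l}\prod_{i=1}^m\binom{a_i}{\mu_i}\binom{l_i}{j_i}\,
 \gamma^{n_ia_i}\,(\beta_i-\alpha_{i,w})^{l_i-j_i}.
\end{equation}
Consider a non-zero term, and let $W$ be the weight of $(g,a,l)$. By
Lemma~\ref{lem:aux}(1), $W\ge-\eta mN$. By \eqref{eq:approx} and \eqref{eq:index},
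\[
 \log\prod_i\bigl|\gamma^{n_ia_i}(\beta_i-\alpha_{i,w})^{l_i-j_i}\bigr|_w
 \le-W-\frac N2\sum_i\nu_{i,w}+\nu_*N+\sum_iJ_i\log^+|\beta_i|_w .
\]
Put $|a|=\sum_i|a_i|$. By \eqref{eq:entry} and Lemma~\ref{lem:eis}(1), the other factors of
the term contribute at most $\log|P|_w+O(|a|+N/\Lambda)$. Since $n_i\ge\Lambda$,
\eqref{eq:support2} gives
\[
 |a|\le\frac c\Lambda\sum_in_i\bigl(\ell_v(a_i)+cI_i\bigr)=O\Bigl(\frac{|W|+N}\Lambda\Bigr).
\]
So $2^{|a|}$ times the absolute value of the term has logarithm at most
\[
 B_w-\frac N2\sum_i\nu_{i,w}+\nu_*N-W+O\Bigl(\frac{|W|+N}\Lambda\Bigr).
\]
For large $\Lambda$ this bound decreases as $W$ increases, so we may replace $W$ by
$-\eta mN$. Finally $\sum_{a,l}2^{-|a|}\leq e^{O(N/\Lambda)}$, and \eqref{eq:at} follows.
\end{proof}

\section{End of the proof}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiply the bounds of Proposition~\ref{prop:upper} by $\delta_w$ and sum over the places of
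$E$. As $J_iH_i\le N$,
\[
 \sum_w\delta_wB_w\le h(P)+mN=mN+O(N/\Lambda).
\]
By Lemma~\ref{lem:eis}(2) and \eqref{eq:index}, the terms with $A_{i,w}$ contribute at most
$cN+O(N/\Lambda)$. By \eqref{eq:approx}, $\sum_{w\mid S}\delta_w\nu_{i,w}\ge2+\varepsilon$
for each $i$. The product formula for $\xi\ne0$ now gives
\[
 0\le mN-\Bigl(1+\frac\varepsilon2\Bigr)mN+q\eta mN+cN+O(N/\Lambda).
\]
Here $q\eta=\varepsilon/8$, and $c$ does not depend on $m$. We may therefore suppose that
$m$ was chosen with $c\le\varepsilon m/8$. Then $0\le-\varepsilon m/4+O(1/\Lambda)$, which
is false for large $\Lambda$.
\end{proof}

\section{Solutions of small height}\label{sec:small}

The next lemma is an instance of the method of Corvaja and Zannier \cite{CZ98,CZ02}. We keep
the setting of Section~\ref{sec:labels}, in which $f$ splits over each $\cA_v$. For large
$n$, the roots of $f(\gamma^n,X)$ in $k_v$ are the $x_v(\theta)$, with $\theta\in\cB$ a root
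of $f$. For any given $C'$, truncating $\iota_v(\theta)$ gives a Laurent polynomial
$\theta^*$ with
\begin{equation}\label{eq:trunc}
 |x_v(\theta)-\theta^*(\gamma^n)|_v\le e^{-C'n}\qquad\text{for large }n .
\end{equation}

\begin{lemma}\label{lem:cz}\leavevmode
\begin{enumerate}
\item Let $C,\varepsilon>0$. There is a non-zero $Q\in k[T^{\pm1}][X]$ such that
$Q(\gamma^n,\beta)=0$ whenever $n$ is large, $\beta\in k$, $h(\beta)\le Cn$, and
\[
 \sum_{v\in S}\delta_v\log^+\frac1{|\beta-x_v(\theta_v)|_v}\ge(2+\varepsilon)h(\beta)+\varepsilon n
\]
for some roots $\theta_v$ of $f$.
\item Suppose that $S$ is the set of archimedean places. There are finitely many
$A\in k[T^{\pm1}]$ such that, for large $n$, every root of $f(\gamma^n,X)$ in $\Z$ is one of
the numbers $A(\gamma^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Sigma$ consist of $S$, $S_0$ and the archimedean places.

(1) We may fix the $\theta_v$. Take $C'$ large in \eqref{eq:trunc}, and put
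$\lambda_v=\log^+|\beta-\theta_v^*(\gamma^n)|_v^{-1}$. Then
$\sum_{v\in S}\delta_v\lambda_v\ge(2+\varepsilon)h(\beta)+\varepsilon n/2$ for large $n$. We
may also fix the set of $v$ with $\lambda_v>0$.

Let $Z$ be the number of $a$ with $|a|\le I$. Let $Z'$ be the number of these $a$ for which
all exponents of all the $T^a\theta_v^*$ again have size at most $I$. Fix $I$ so large that
$(2+\varepsilon)Z'\ge2Z$. Consider the vector
\[
 y=(\gamma^{na},\ \gamma^{na}\beta)_{|a|\le I}\in k^{2Z}.
\]
At each $v\in\Sigma$ take the coordinate forms. If $v\in S$ and $\lambda_v>0$, replace
$\gamma^{na}\beta$ by $\gamma^{na}(\beta-\theta_v^*(\gamma^n))$ for the $Z'$ exponents
above. This is a triangular change, so the forms stay independent. The range of $a$ is
symmetric, and $h(y)=h(\beta)+\sum_{v\in\Sigma}\delta_v\max_a\log|\gamma^{na}|_v$. Hence the
sum in Theorem~\ref{thm:subspace} is at least
\[
 2Z\bigl(h(y)-h(\beta)\bigr)+Z'\sum_{v\in S}\delta_v\lambda_v\ \ge\ 2Zh(y)+Z'\varepsilon n/2 .
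\]
Since $h(y)=O(n)$, the vectors $y$ lie in finitely many hyperplanes. This includes the $y$
at which one of the forms vanishes. Each hyperplane is given by a non-zero polynomial in
$(\gamma^n,\beta)$, and we take for $Q$ their product.

(2) Let $\beta\in\Z$ be a root. We may fix roots $\theta_v$ of $f$ with
$\beta=x_v(\theta_v)$ for $v\in S$. Take $C'=1$, and let $I$ bound the sizes of the
exponents of the $\theta_v^*$. Consider $y=(\beta,(\gamma^{na})_{|a|\le I})$. Use the
coordinate forms, with $\beta$ replaced by $\beta-\theta_v^*(\gamma^n)$ for $v\in S$. We
have $|y|_v=1$ outside $\Sigma$, so the sum in Theorem~\ref{thm:subspace} is at least
$(Z+1)h(y)+n$. Again $h(y)=O(n)$, and we get finitely many linear relations. By
Lemma~\ref{lem:dominant}, a relation not involving $\beta$ fails for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:thue}]
Choose $\gamma$ and $S$ as in the proof of Corollary~\ref{cor:main}, including the roots of
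$b_n$. We may split the $n$ into finitely many arithmetic progressions and reparametrize
each of them. By symmetry we consider only solutions with $|x|\le|y|$. By
Lemma~\ref{lem:split} we may then assume that $F_n(X,1)=f(\gamma^n,X)$ and
$b_n=b(\gamma^n)$, where $b$ is a non-zero Laurent polynomial and $f$ splits over each
$\cA_v$.

Put $\beta=x/y$. Since $d\ge3$, Corollary~\ref{cor:main}(2) gives
$h(\beta)\le\log|y|\le Cn$.

Factor $F_n=\prod_i(p_iX+q_iY)$ over $\C$, and put $L_i=p_ix+q_iy$. Then
\[
 \prod_{i<j}\Bigl(\frac{p_iq_j-p_jq_i}{L_iL_j}\Bigr)^2=\frac{D_n}{b_n^{2d-2}} .
\]
The right side is a quotient of power sums with positive roots, and it tends to infinity in
absolute value. So it grows exponentially. Thus there is a constant $c>0$ such that, for
large $n$, $|p_iq_j-p_jq_i|\ge e^{cn}|L_iL_j|$ for some $i\neq j$. Now
$(p_iq_j-p_jq_i)y=p_iL_j-p_jL_i$, and therefore $|p_i/L_i|+|p_j/L_j|\ge e^{cn}|y|$. Hence
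some complex root $\vartheta$ of $F_n(X,1)$ satisfies
\[
 |\beta-\vartheta|\le2e^{-cn}y^{-2}.
\]
Since $\beta$ and $F_n$ are rational, the same holds at every archimedean place of $k$. As
$h(\beta)\le Cn$, Lemma~\ref{lem:cz}(1) applies with $\varepsilon=c/(2C+2)$. We get
$Q(\gamma^n,\beta)=0$ for a fixed $Q\ne0$. By Lemma~\ref{lem:dominant} we may assume that
$Q$ involves $X$.

We also have $y^df(\gamma^n,\beta)=b(\gamma^n)$. The resultant in $X$ of $Q$ and $Y^df-b$ is
a polynomial in $(T,Y)$ which vanishes at $(\gamma^n,y)$. It is non-zero, as one sees by
putting $Y=0$. So $\beta$ and $y$ satisfy fixed non-zero polynomial equations over
$k[T^{\pm1}]$, specialized at $T=\gamma^n$. Then so does their product $x$.

Apply Lemma~\ref{lem:split} and Lemma~\ref{lem:cz}(2) to the equations for $x$ and $y$. On
each of finitely many progressions $n=et+r$ we obtain $(x,y)=(A(\gamma^t),B(\gamma^t))$ for
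large $t$, with $(A,B)$ in a finite set of pairs of Laurent polynomials. Discard the pairs
that occur only finitely often. By Lemma~\ref{lem:dominant}, the others satisfy the equation
identically. If all the given roots are rational, the $\gamma_j$ are positive rational
numbers, which gives the last assertion.
\end{proof}

\section{Remarks}

\begin{remark}[The families occur]
The equation $x^3-(2^n+1)y^3=1$ has the solutions $(n,x,y)=(3t,-2^t,-1)$. So the families in
Theorem~\ref{thm:thue} cannot be omitted. Here $x/y=2^t$ lies within $2^{-2t}$ of
$(2^n+1)^{1/3}$, and $y/x$ lies within $2^{-4t}$ of its inverse. So the second term on the
right of \eqref{eq:main} cannot be replaced by $o(n)$.
\end{remark}

\begin{remark}[Where the hypotheses enter]
The separation hypothesis is used twice. It makes the sheets converge at $\gamma^n$
(Lemma~\ref{lem:label}), and it keeps $\gamma^n$ off hypersurfaces of small height
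(Lemma~\ref{lem:dominant}). That $\gamma^n$ is a unit outside a fixed finite set is what
allows Lemma~\ref{lem:aux}(2). For a general parameter in place of $\gamma^n$, the $m$
members would have denominators at different primes. The law of large numbers would then not
apply at those primes, and the degree in $T$ would contribute to the main term in
Section~\ref{sec:end}.
\end{remark}

\end{document}
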